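# ψ-mixing implies Gaussian concentration, whatever the mixing rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every stationary ψ-mixing process satisfies the Gaussian concentration bound (McDiarmid's inequality), with no assumption on the mixing rate. The bound therefore holds for the equilibrium state of every potential with Bowen's property. This proves the summable-variation conjecture of Chazottes, Moles and Ugalde and removes all rate assumptions from their theorem. The same method proves the ψ-mixing case of the Ibragimov–Iosifescu conjecture on the central limit theorem. Finally, we show that the exact continuity threshold for Gaussian concentration of positive $g$-measures is $\sum_n \operatorname{var}_n(g)/\sqrt n<\infty$.

## 1. Introduction

Let $(X_i)_{i\in\mathbb Z}$ be a strictly stationary process in a standard Borel space. For a bounded measurable function $f$ of $n$ variables, let $\delta_i f$ be its oscillation in the $i$-th variable, and put $\|\delta f\|^2=\sum_i(\delta_if)^2$. Writing $f$ also for $f(X_1,\dots,X_n)$, the *Gaussian concentration bound* is

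$$\log E\,e^{f-Ef}\le C\|\delta f\|^2\qquad\text{for all $n$ and all $f$.}\tag{GCB}$$

### Previous results

**Equilibrium states.** Chazottes and Gouëzel [CG] proved Gaussian concentration for Lipschitz potentials. Chazottes, Moles and Ugalde [CMU] extended it to Walters potentials with sufficiently fast rates, such as $\operatorname{var}_n\varphi=O(n^{-\alpha})$ with $\alpha>2$. They conjectured that $\sum\operatorname{var}_n\varphi<\infty$ suffices.

Chazottes, Gallo and Takahashi [CGT1] proved (GCB) for *normalized* potentials ($g$-functions), under summable variation or a Dobrushin condition. The standard estimate for normalization replaces the variations by their tail sums. For general potentials, their theorem thus gives the condition $\sum n\operatorname{var}_n\varphi<\infty$.

**Mixing processes.** The general bounds in [M, R, S, CCKR, KR] require summable mixing or coupling coefficients, for instance $\sum\phi(n)<\infty$. The recent criterion of [CGT2] requires a finitary coding with a moment condition.

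**The central limit theorem.** Ibragimov and Iosifescu conjectured the central limit theorem and the invariance principle for stationary $\phi$-mixing sequences with finite variance and $\operatorname{Var}S_n\to\infty$. The classical results need an extra hypothesis: a moment of order $2+\varepsilon$ [IL], a logarithmic mixing rate [I], or Lindeberg's condition [P].

**Positive $g$-functions.** Square-summable variations imply uniqueness [JO], while $\ell^{2+\varepsilon}$ variations do not [BHS]. For variations $O(n^{-1/2-\varepsilon})$, Gallesco and Takahashi [GT] obtained polynomial mixing rates, not summable in general, and a Hoeffding-type inequality for averages. Whether summable variation is the sharp condition for (GCB) was left open in [CGT1].

### New results

Say that the process satisfies $Q(m,B)$, where $m\ge0$ and $B\ge2$, if

$$B^{-1}P(A)P(A')\le P(A\cap A')\le B\,P(A)P(A')$$

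for all $A\in\sigma(X_i:i\le0)$ and $A'\in\sigma(X_i:i>m)$. The process is *ψ-mixing* if the ratio $P(A\cap A')/(P(A)P(A'))$ tends to $1$ uniformly as $m\to\infty$. This convergence can be arbitrarily slow [KO]. Every ψ-mixing process satisfies $Q(m,2)$ for some $m$.

**Theorem 1.** *A stationary process satisfying $Q(m,B)$ satisfies* (GCB), *with $C$ depending only on $m$ and $B$. In particular, every stationary ψ-mixing process satisfies* (GCB).

Let $(\Omega,T)$ be a topologically mixing one-sided subshift of finite type, with metric $d_\theta(x,y)=\theta^{\min\{i\ge 0:\,x_i\ne y_i\}}$. A continuous potential $\varphi$ has *Bowen's property* if $\sup_n\operatorname{var}_n(S_n\varphi)<\infty$. Here $S_n\varphi=\sum_{i<n}\varphi\circ T^i$, and $\operatorname{var}_n$ is the largest oscillation on an $n$-cylinder. Summable variation implies Walters' condition, which implies Bowen's property.

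**Theorem 2.** *Let $\mu$ be the equilibrium state of a potential with Bowen's property. There is $C$ such that, for every $n$ and every separately $d_\theta$-Lipschitz $\Phi:\Omega^n\to\mathbb R$, the function $F(x)=\Phi(x,Tx,\dots,T^{n-1}x)$ satisfies*

$$\log\int e^{F-\int F\,d\mu}\,d\mu\le C\sum_{j=0}^{n-1}\operatorname{Lip}_j(\Phi)^2 .$$

**Theorem 3.** *Let $(X_i)$ be real, stationary and ψ-mixing, with $EX_0=0$ and $EX_0^2<\infty$. Put $S_n=X_1+\dots+X_n$, and assume $ES_n^2\to\infty$. Then $ES_n^2/n\to\sigma^2\in(0,\infty)$, and $(S_{\lfloor nt\rfloor}/(\sigma\sqrt n))_{0\le t\le1}$ converges in law to standard Brownian motion.*

For the last theorem, let $g(a\mid x)$ be a continuous, strictly positive transition kernel on a finite alphabet, where $x=(\dots,x_{-2},x_{-1})$ is the past. A *$g$-measure* is a stationary law with these conditional probabilities. Let $v_n$ be the supremum of $|g(a\mid x)-g(a\mid y)|$ over all $a$ and all pasts $x,y$ that agree in their last $n$ symbols.

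**Theorem 4.**

*(a) If $\sum_{n\ge1}v_n/\sqrt n<\infty$, then the $g$-measure satisfies* (GCB).

*(b) Let $w_n>0$ be nonincreasing with $\sum w_n/\sqrt n=\infty$. There is a kernel on $\{\pm1\}$, with $\frac14\le g\le\frac34$ and $v_n\le w_n$ for $n\ge1$, whose $g$-measure is unique, is $\phi$-mixing, and has $\operatorname{Var}(S_n)/n\to\infty$. In particular* (GCB) *fails.*

Part (b) also shows that ψ-mixing cannot be replaced by $\phi$-mixing in Theorem 1.

### Method

The main new step is in Sections 2 and 3. We show that $Q(m,B)$ forces the dependence carried by the individual dyadic scales to be *summable*, even though the mixing rate can be arbitrarily slow.

To see why, cut the process at a point $t$, making the two sides independent. Consider the range, as $t$ varies in a window, of the resulting likelihood ratio. Its expectation is bounded, and it increases with the window. We prove that dependence at a given scale forces it to increase near that scale.

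The other steps adapt known ideas. Section 4 uses a stopping argument of Ottaviani and John–Nirenberg type (compare [P]). Section 5 uses bisection as in [I], with averaging over the cut as in [BCC]. Section 6 uses block comparisons in the spirit of [JOP, GT], and majority kernels as in [BK].

**Conventions.** Intervals consist of integers. For $I=(a,b]$ we write $|I|=b-a$, and $\bar I=\{a,\dots,b\}$ is its set of cut points. Unlabelled norms are $L^2$ or $\ell^2$ norms. To *freeze* a coordinate is to replace it by a fixed value. By the monotone class theorem, $Q(m,B)$ says that the joint law of $(X_i)_{i\le0}$ and $(X_i)_{i>m}$ has a density in $[1/B,B]$ with respect to the product of their laws.

## 2. Dependence across scales

In this section $Y$ is a stationary process satisfying $Q(0,B)$, and $\mathcal F_I=\sigma(Y_i:i\in I)$. All constants depend only on $B$.

### 2.1. Correlations

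Put $\gamma=1-1/B$. The joint law of past and future equals $1/B$ times the product law, plus $\gamma$ times another coupling of the same marginals. Hence

$$|E\,ZZ'|\le\gamma\|Z\|\,\|Z'\|\tag{1}$$

for centered $Z\in L^2(\mathcal F_{(-\infty,t]})$ and $Z'\in L^2(\mathcal F_{(t,\infty)})$.

Define $\kappa\in(0,\frac12)$ by $2^{1-\kappa}=\sqrt{2+2\gamma}$. Let $k$ be a power of two, and let $I_1,\dots,I_k$ be consecutive intervals. By (1) and induction, centered variables $Z_i\in L^2(\mathcal F_{I_i})$ of norm at most one satisfy $\|\sum Z_i\|\le k^{1-\kappa}$. By duality, every centered $Z\in L^2$ satisfies

$$\frac1k\sum_{i=1}^k\|E[Z\mid\mathcal F_{I_i}]\|\le k^{-\kappa}\|Z\|.\tag{2}$$

### 2.2. Cut densities

Let $\pi(I)$ be the density of $Y_I$ with respect to the product of its one-site marginals, evaluated at $Y_I$, with $\pi(\emptyset)=1$. For $a\le t\le b$ put

$$L_t(a,b]=\frac{\pi(a,t]\,\pi(t,b]}{\pi(a,b]}\in[1/B,B].$$

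Let $P^t$ be the product of the laws of $Y_{(-\infty,t]}$ and $Y_{(t,\infty)}$. Then $L_t(I)$ is $dP^t/dP$ on $\mathcal F_I$. Therefore

$$E[L_t(I')\mid\mathcal F_I]=L_t(I)\qquad(I\subset I',\ t\in\bar I).\tag{3}$$

Define

$$U^\pm(I)=\max_{t\in\bar I}\big(\pm L_t(I)\big),\qquad u^\pm(n)=E\,U^\pm(0,n],\qquad s(n)=\max_\pm\|U^\pm(0,n]-u^\pm(n)\|.$$

By (3), $U^\pm(I)\le E[U^\pm(I')\mid\mathcal F_I]$ for $I\subset I'$, so $u^+$ and $u^-$ are nondecreasing. Put

$$G(x)=u^+(\lfloor x\rfloor)+u^-(\lfloor x\rfloor)\in[0,B]\quad(x\ge1),\qquad G(x)=-1\quad(0\le x<1).$$

The function $G$ is bounded and nondecreasing. The value $-1$ only serves to absorb trivial cases.

If $R$ is an integer, $|I|\le R$, and $k$ is a power of two, then

$$\big\|(U^\pm(I)-u^\pm(kR))_+\big\|\le k^{-\kappa}s(kR).\tag{4}$$

Indeed, split $(0,kR]$ into $k$ intervals of length $R$, and apply (2) to $Z=U^\pm(0,kR]-u^\pm(kR)$. By stationarity we may place $I$ inside the interval $I_i$ minimizing $\|E[Z\mid\mathcal F_{I_i}]\|$. Then (4) follows from $U^\pm(I)-u^\pm(kR)\le E[Z\mid\mathcal F_I]$.

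### 2.3. The key estimate

For $a'\le a\le b\le b'$ define

$$H(a',a,b,b')=\log\frac{\pi(a',b']\,\pi(a,b]}{\pi(a',b]\,\pi(a,b']}.$$

This measures the conditional dependence of $Y_{(a',a]}$ and $Y_{(b,b']}$ given $Y_{(a,b]}$. For *every* $t\in[a,b]$,

$$H(a',a,b,b')=\log L_t(a',b]+\log L_t(a,b']-\log L_t(a',b']-\log L_t(a,b].\tag{5}$$

For an integer $R\ge1$ and a real $r\in[0,R]$, let $\Gamma(r,R)$ be the largest of the following numbers:

- $\|H(a',a,b,b')\|$, where $b-a\ge r$ and $b'-a'\le R$;
- $s(n)$, where $r\le n\le R$.

These numbers are bounded in terms of $B$.

**Lemma 5.** *There are a power of two $K\ge16$ and a constant $C$ such that*

$$\Gamma(r,R)\le\tfrac12\Gamma(r/K,KR)+C\,[G(KR)-G(r/K)].$$

*Proof.* Put $K=16k$, where the power of two $k$ is chosen at the end. Write

$$\Gamma'=\Gamma(r/K,KR),\qquad \Delta=G(KR)-G(r/K).$$

If $r<K$, then $\Delta\ge1$ and the claim is trivial. Assume $r\ge K$. The constants $C$ below do not depend on $k$.

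Fix $a'\le a\le b\le b'$ with $b-a\ge r$ and $b'-a'\le R$. Call the four intervals in (5) the *large windows*. Put $h=k\lfloor r/(6k)\rfloor\ge r/12$. Choose two disjoint intervals $D_1,D_2\subset(a,b]$ of length $3h$.

*Step 1: upper deviations.* Put $\bar u^\pm=u^\pm(kR)$ and $e(I)=\sum_\pm(U^\pm(I)-\bar u^\pm)_+$. By (4),

$$\|e(I)\|\le2k^{-\kappa}\Gamma'\qquad(|I|\le R).\tag{6}$$

*Step 2: a stretch on which enlarging the window affects all cuts alike.* Fix $i\in\{1,2\}$ and write $D_i=(\alpha,\beta]$. For a large window $D=(x,y]$ and $t\in\bar D_i$, direct cancellation gives

$$\frac{L_t(D)}{L_t(D_i)}=\frac{\pi(x,\alpha]\,\pi(\alpha,\beta]\,\pi(\beta,y]}{\pi(x,y]}\cdot\frac1{L_\alpha(x,t]\,L_\beta(t,y]}.\tag{7}$$

The first factor does not depend on $t$. By (3), $t\mapsto L_\alpha(x,t]$ is a martingale and $t\mapsto L_\beta(t,y]$ is a reverse martingale. There are at most four such processes, since $x\in\{a,a'\}$ and $y\in\{b,b'\}$.

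Across the middle third of $D_i$, the increments of their logarithms are, up to sign,

$$H(x,\alpha,\alpha+h,\alpha+2h)\quad\text{and}\quad H(\alpha+h,\alpha+2h,\beta,y).$$

These have norm at most $\Gamma'$. The logarithm is bi-Lipschitz on $[1/B,B]$, so the increments of the martingales themselves have norm at most $B\Gamma'$.

Split the middle third into $k$ intervals of length $h/k$. For such an interval $S$, let $\omega(S)$ be the sum of the oscillations over $\bar S$ of the four logarithms. Orthogonality of increments and Doob's inequality give $\sum_S\|\omega(S)\|^2\le C\Gamma'^2$. Hence there is a deterministic interval $S_i$ such that $\omega_i=\omega(S_i)$ satisfies

$$\|\omega_i\|\le Ck^{-1/2}\Gamma'.\tag{8}$$

By (7), for each large window $D$, the function $t\mapsto\log(L_t(D)/L_t(D_i))$ oscillates by at most $\omega_i$ on $\bar S_i$.

*Step 3: the stretch contains nearly extremal cuts.* Put

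$$M_i^\pm=\max_{t\in\bar S_i}\big(\pm L_t(D_i)\big),\qquad d_i=\sum_\pm(\bar u^\pm-M_i^\pm)_+ .$$

By (3), $EM_i^\pm\ge u^\pm(h/k)$, and $h/k\ge r/K$. Use the identity $z_+=z+(-z)_+$, the inequality $M_i^\pm\le U^\pm(D_i)$, and (6). This gives

$$Ed_i\le\Delta+Ee(D_i)\le\Delta+2k^{-\kappa}\Gamma'.$$

The variable $d_i$ is $\mathcal F_{D_i}$-measurable, and $D_1,D_2$ are disjoint. So $Q(0,B)$ turns this $L^1$ bound into an $L^2$ bound:

$$\|\min(d_1,d_2)\|\le(E\,d_1d_2)^{1/2}\le\sqrt B\,(\Delta+2k^{-\kappa}\Gamma').\tag{9}$$

*Step 4: conclusion.* Let $D$ be a large window. At a cut $t$ attaining $M_i^+$, we have $L_t(D_i)\ge\bar u^+-d_i$ and $L_t(D)\le\bar u^++e(D)$. Thus

$$L_t(D)-L_t(D_i)\le e(D)+d_i.$$

Likewise, at a cut attaining $M_i^-$, this difference is at least $-e(D)-d_i$. Together with the oscillation bound of Step 2, these inequalities give

$$\max_{t\in\bar S_i}\left|\log\frac{L_t(D)}{L_t(D_i)}\right|\le B\,(e(D)+d_i)+\omega_i.\tag{10}$$

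Evaluate (5) at any $t\in\bar S_i$, and subtract $\log L_t(D_i)$ from each of the four logarithms. Then (10) bounds $|H(a',a,b,b')|$. Also,

$$-d_i-\max_{t\in\bar S_i}|L_t(a,b]-L_t(D_i)|\le U^\pm(a,b]-\bar u^\pm\le e((a,b]).$$

All this holds for both $i=1$ and $i=2$. Hence $|H(a',a,b,b')|$ and $|U^\pm(a,b]-\bar u^\pm|$ are bounded by

$$C\Big(\min(d_1,d_2)+\omega_1+\omega_2+\sum_{D\text{ large}}e(D)\Big).$$

A standard deviation is at most the $L^2$ distance to any constant. So (6), (8) and (9) yield $\Gamma(r,R)\le C\Delta+Ck^{-\kappa}\Gamma'$. Choose $k$ with $Ck^{-\kappa}\le\frac12$. ∎

### 2.4. Mixing within a finite window

For $a\le t\le t'\le b$, let $\nu$ be the product of the laws of $Y_{(a,t]}$ and $Y_{(t',b]}$. Let $\rho$ be the density of their joint law with respect to $\nu$. Define

$$\chi(r,R)=\sup\{\|\rho-1\|_{L^2(\nu)}:\ t'-t\ge r,\ b-a\le R\}\le B.$$

**Proposition 6.** *There are $\lambda<1$ and $C$ such that, for $0\le r\le R$,*

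$$\chi(r,R)\le C\sum_{i\ge1}\lambda^i\,[G(K^iR)-G(r/K^i)].$$

*Proof.* We first show that, for integers $h\ge1$ with $2h\le R$,

$$\chi(2h,R)\le\gamma\,\chi(h,R)+C_1\Gamma(h,R).\tag{11}$$

By Jensen's inequality it suffices to consider a gap of exactly $2h$. Write

$$\xi=Y_{(a,t]},\qquad \eta=Y_{(t+h,t+2h]},\qquad \zeta=Y_{(t+2h,b]}.$$

We work under $P^{t+h}$, for which $\xi$ is independent of $(\eta,\zeta)$. Let $\rho,\rho',\rho''$ be the densities of $P$ with respect to $P^{t+h}$ on $\sigma(\xi,\eta,\zeta)$, $\sigma(\xi,\eta)$ and $\sigma(\xi,\zeta)$ respectively. Then

$$\rho''-1=E[\rho'-1\mid\xi,\zeta]+E[\rho-\rho'\mid\xi,\zeta].$$

For fixed $\xi$, $\rho'-1$ is a centered function of $\eta$. By (1), the first term therefore has norm at most $\gamma\|\rho'-1\|\le\gamma\chi(h,R)$.

The variable $\rho-\rho'$ is the conditional expectation, given $(\xi,\eta,\zeta)$, of

$$\frac1{L_{t+h}(a,b]}-\frac1{L_{t+h}(a,t+2h]}.$$

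This difference has modulus at most $B\,|H(a,t+h,t+2h,b)|$. Since $P^{t+h}\le BP$, we obtain (11).

Now put $W=\chi+4C_1\Gamma$ and $\lambda=\max(\gamma,\frac34)$. For $r\ge K$, Lemma 5 and (11) with $h=\lfloor r/2\rfloor$ give

$$W(r,R)\le\lambda W(r/K,KR)+C[G(KR)-G(r/K)].$$

For $r<K$ this is trivial, because the bracket is at least one. Iterate, using that $W$ is bounded. ∎

For a power of two $N$, define

$$\varepsilon(N)=\sum_{r\in\{1,2,4,\dots,N\}}(r/N)^{1/4}\,\chi(\lfloor r/2\rfloor,N).$$

Insert Proposition 6 and group the geometric weights. For some $\vartheta<1$ we get

$$\varepsilon(2^j)\le C\sum_{i\ge1}\vartheta^i\,[G(2^{j+i})-G(2^{j-i})].$$

For fixed $i$, summing the brackets over $j$ counts each dyadic increment of $G$ at most $2i$ times. In particular $\sum_j\varepsilon(2^j)\le C$. Treating $i\le J/16$ and $i>J/16$ separately, we obtain a localized version:

$$\sum_{J/8\le j\le J/2}\varepsilon(2^j)\le C\,[G(2^J)-G(2^{J/16})]+C/J\qquad(J\ge1).\tag{12}$$

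## 3. Allowing a gap

Now let $X$ satisfy $Q(m,B)$. Constants may depend on $m$ and $B$. For $\ell>m$, the block process

$$Y^{(\ell)}_i=(X_{(i-1)\ell+1},\dots,X_{i\ell-m})$$

is stationary and satisfies $Q(0,B)$. We attach the index $\ell$ to its associated quantities. To make the omitted coordinates negligible, $\ell$ must grow with the scale. The next proposition shows that summability survives.

**Proposition 7.** *There is $p_0=p_0(m,B)$ and, for each $p\ge p_0$, a factorization $2^p=N_p\ell_p$ into powers of two, such that $\ell_p>m$, $16\le N_p\le2^{p/3}$, and the numbers $\epsilon_p=\varepsilon_{\ell_p}(N_p)$ satisfy $\sum_{p\ge p_0}\epsilon_p\le C$.*

*Proof.* We first compare different block lengths. If $\ell'\ge\ell^2+m$ and $k$ is a power of two, then

$$G_\ell(\ell)\le G_{\ell'}(2k)+2B(\ell+1)k^{-\kappa}.\tag{13}$$

To see this, let $0\le t\le\ell$. The variable $L_t^{(\ell)}(0,\ell]$ is the density of the product law with respect to the joint law for two groups of $X$-coordinates. One group lies among the $\ell'-m$ coordinates preceding the gap $(t\ell-m,t\ell]$. The other lies among the $\ell'-m$ coordinates following it. Hence $L_t^{(\ell)}(0,\ell]$ is a conditional expectation of a translate of $L_1^{(\ell')}(0,2]$. By Jensen's inequality and (4) with $R=2$,

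$$E\big(\pm L_t^{(\ell)}(0,\ell]-u_{\ell'}^\pm(2k)\big)_+\le Bk^{-\kappa}.$$

Summing over $t$ and the two signs proves (13).

Choose an integer $J_0\ge32$ with $2^{J_0}>m$, and put $J_{q+1}=\lfloor4J_q/3\rfloor\ge5J_q/4$. For $9J_q/8\le p<9J_{q+1}/8$, set $\ell_p=2^{J_q}$ and $N_p=2^{p-J_q}$. Then $J_q/8\le\log_2N_p\le J_q/2$, which gives the stated bounds on $N_p$. Put

$$a_q=G_{2^{J_q}}(2^{J_q/16}),\qquad b_q=G_{2^{J_q}}(2^{J_q}).$$

By (12),

$$\sum_p\epsilon_p\le C\sum_q(b_q-a_q)+C.$$

Apply (13) with $\ell=2^{J_q}$, $\ell'=2^{J_{q+d}}$ and $k=2^{\lfloor J_{q+d}/16\rfloor-1}$. For a sufficiently large $d=d(B)$, we have $\ell'\ge\ell^2+m$ and $k^\kappa\ge\ell^2$ for all $q$. Thus $b_q\le a_{q+d}+4B\,2^{-J_q}$. Since $0\le a_q\le B$, telescoping bounds the partial sums of $\sum_q(b_q-a_q)$ by $dB+C$. ∎

## 4. From variance to Gaussian concentration

We continue to assume $Q(m,B)$. Let $V_n$ be the least number $V\ge1$ such that $\operatorname{Var}f\le V\|\delta f\|^2$ for all functions of $n$ consecutive coordinates. It is nondecreasing in $n$, and $V_n\le n$.

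**Lemma 8.** *Every bounded function $f$ of $n$ consecutive coordinates satisfies*

$$\|f-Ef\|_4\le C\sqrt{V_n}\,\|\delta f\|,\qquad \log Ee^{f-Ef}\le CV_n\|\delta f\|^2.$$

*Proof.* *Exponential tails.* Let $q(x)$ be the supremum of $P(|f-Ef|>x)$ over functions of $X_1,\dots,X_n$ with $\|\delta f\|\le1$. For such an $f$, put

$$f_k(x_1,\dots,x_k)=Ef(x_1,\dots,x_k,X_{k+1},\dots,X_n),\qquad M_k=f_k(X_1,\dots,X_k).$$

The expectation defining $f_k$ is unconditional. Consequently $M_0=Ef$, $M_n=f$, and $|M_k-M_{k-1}|\le\delta_kf\le1$. Freezing the $m$ coordinates after time $k$ changes $f$ by at most $\sqrt m$. So $Q(m,B)$ gives

$$P\big(|M_n-M_k|>x+2\sqrt m\ \big|\ X_1,\dots,X_k\big)\le Bq(x).\tag{14}$$

Put $x_0=\sqrt{8BV_n}$, so that $q(x_0)\le1/(8B)$ by Chebyshev's inequality. Let $\tau$ be the first $k$ with $|M_k-M_0|>2x_0+2\sqrt m$. By (14), $\frac78P(\tau\le n)\le q(x_0)$, and hence $P(\tau\le n)\le1/(7B)$. Applying (14) at time $\tau$ once more, and taking the supremum over $f$, we get

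$$q(x+2x_0+4\sqrt m+1)\le q(x)/7\qquad(x\ge0).$$

Thus $q$ decays exponentially on the scale $\sqrt{V_n}$. This proves the fourth-moment bound. Expanding the exponential also gives a number $a=1/(C\sqrt{V_n})\le1$ such that

$$Ee^{f-Ef}\le e^{\|\delta f\|^2/a^2}\qquad\text{if }\|\delta f\|\le a.\tag{15}$$

*General $f$.* Let $c=\|\delta f\|>a$. Partition $(0,n]$ from left to right, ending an interval as soon as its sum of $(\delta_if)^2$ exceeds $a^2$. There are $J\le2c^2/a^2$ intervals. Freeze the last $m+1$ coordinates of each, or all of them if it is shorter. The resulting function $\tilde f$ satisfies

$$|f-\tilde f|\le c\sqrt{(m+1)J}\le Cc^2/a^2.$$

It depends on at most $J$ blocks, separated by gaps longer than $m$. On each block the norm of $\delta\tilde f$ is at most $a$. The joint law of the blocks is at most $B^J$ times the product of their laws.

Let $z$ be the mean of $\tilde f$ under this product law. Integrating one block at a time with (15), we get

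$$Ee^{\pm(f-z)}\le B^Je^{Cc^2/a^2}\le e^{C'c^2/a^2}.$$

Jensen's inequality gives $|Ef-z|\le C'c^2/a^2$, and the second claim follows. ∎

## 5. Proofs of Theorems 1, 2 and 3

### Proof of Theorem 1

By Lemma 8, it suffices to bound $V_n$. Let $2^{p-2}<n\le2^{p-1}$ with $p\ge p_0$. Write $N=N_p$, $\ell=\ell_p$, $Y=Y^{(\ell)}$ and $V=V_{\lfloor3n/4\rfloor}$. We claim that

$$\sqrt{V_n}\le\big(1+C\epsilon_p+m2^{-p/6}\big)\sqrt V.\tag{16}$$

When $n\mapsto\lfloor3n/4\rfloor$ is iterated, each $p$ occurs at most three times. So (16) and Proposition 7 give $\sup_nV_n\le C(m,B)$.

*Removing the gaps.* Take a function $f$ of $n$ variables with $\|\delta f\|\le1$. By stationarity we may evaluate it on $X_{(z,z+n]}$ for any $0\le z<\ell$. Each variable falls in a gap of $Y$ for exactly $m$ values of $z$. So, for some $z$, freezing all variables in the gaps changes $f$ by at most $m\sqrt n/\ell\le m2^{-p/6}$.

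Call the new function $f$ again. It is a function of $Y_1,\dots,Y_N$. It remains to prove that $\operatorname{Var}f\le(1+C\epsilon_p)V$. For an interval $I$ of blocks, let $w(I)$ be the sum of $(\delta_if)^2$ over the $X$-coordinates in these blocks.

*Cutting.* Let $\mathcal T$ be the set of integers $t$ with $z+n/4\le t\ell\le z+3n/4$. Then $|\mathcal T|\ge N/8-1\ge N/16$. Fix $t\in\mathcal T$, and let $\nu$ be the product of the laws of $Y_{(0,t]}$ and $Y_{(t,N]}$. Subtract a constant so that $E_\nu f=0$.

On each side of the cut, $f$ depends on at most $3n/4$ consecutive $X$-coordinates. Integrating the two independent sides in turn, and using Lemma 8 for the second bound, we get

$$E_\nu f^2\le V,\qquad\|f\|_{L^4(\nu)}\le C\sqrt V.$$

For $r\ge0$, let $\mathcal G_r=\sigma(Y_{(0,t]},Y_{(t+r,N]})$, and let $\rho_r$ be $dP/d\nu$ on $\mathcal G_r$. This is a reverse martingale under $\nu$, with $\rho_N=1$ and $\|\rho_r-1\|_{L^2(\nu)}\le\chi_\ell(r,N)$.

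Let $f_r$ be obtained from $f$ by integrating out $Y_{(t,t+r]}$ against its unconditional law. It is $\mathcal G_r$-measurable. The measure $\nu$ is at most $B$ times the measure that is also cut at $t+r$. So Lemma 8 gives

$$\|f-f_r\|_{L^4(\nu)}\le C\sqrt{V\,w(t,t+r]}.$$

Let $r$ range over $1,2,4,\dots,N$, and put $r'=\lfloor r/2\rfloor$. The difference $\rho_{r'}-\rho_r$ is orthogonal to $\mathcal G_r$-measurable functions, and its norm is at most $\chi_\ell(r',N)$. By Hölder's inequality,

$$\begin{aligned}
\operatorname{Var}f\le E_\nu[f^2\rho_0]
&=E_\nu f^2+\sum_rE_\nu\big[(f-f_r)(f+f_r)(\rho_{r'}-\rho_r)\big]\\
&\le V+CV\sum_r\sqrt{w(t,t+r]}\;\chi_\ell(r',N).
\end{aligned}$$

*Averaging.* The average of $w(t,t+r]$ over $t\in\mathcal T$ is at most $16r/N$. The average of the last sum is therefore at most $4\epsilon_p$. This proves (16). ∎

### Proof of Theorem 2

By [Bo, W], a potential with Bowen's property has a unique equilibrium state, and this state has the Gibbs property

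$$C^{-1}\le\frac{\mu[x_0\cdots x_{n-1}]}{\exp(S_n\varphi(x)-nP(\varphi))}\le C\qquad(x\in\Omega,\ n\ge1),$$

where $P(\varphi)$ is the pressure.

Choose $m$ so that any two admissible words $u,v$ can be joined by a word $w$ of length $m$. Whenever $uwv$ is admissible, the Gibbs property shows that $\mu[uwv]/(\mu[u]\mu[v])$ is bounded above and below by positive constants. Summing over $w$ shows that the stationary coordinate process satisfies $Q(m,B)$ for some $B$.

Put $c_i=\sum_{j\le\min(i,n-1)}\operatorname{Lip}_j(\Phi)\,\theta^{i-j}$. Then $\sum c_i<\infty$ and

$$|F(x)-F(y)|\le\sum_ic_i\mathbf 1_{x_i\ne y_i},\qquad \|c\|^2\le(1-\theta)^{-2}\sum_j\operatorname{Lip}_j(\Phi)^2,$$

the last bound being Young's inequality. For an arbitrary word $z$ of length $M$, put

$$F_M(z)=\inf_{y\in\Omega}\Big\{F(y)+\sum_{i<M}c_i\mathbf 1_{z_i\ne y_i}\Big\}.$$

Then $\delta_iF_M\le c_i$, and $|F_M-F|\le\sum_{i\ge M}c_i$ on $\Omega$. Apply Theorem 1 to $F_M$ and let $M\to\infty$. ∎

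### Proof of Theorem 3

Put $\sigma_n^2=ES_n^2$. Here constants may depend on the process. We use two classical facts about centered stationary $\phi$-mixing sequences with finite variance and $\sigma_n\to\infty$. They apply because ψ-mixing implies $\phi$-mixing.

1. We have $\sigma_n^2=nh(n)$, where $h$ is a slowly varying function of a real variable [IL, Theorem 18.2.3].
2. The invariance principle holds if $n\sigma_n^{-2}E[X_0^2;\,|X_0|>\eta\sigma_n]\to0$ for every $\eta>0$ [P].

By the second fact, it suffices to show that $h(n)$ has a finite positive limit.

Let $n=2^p=N\ell$ be as in Proposition 7, with $p$ large. For an interval $I$ of $r\le N$ blocks, let $Z(I)$ be the sum of the $X$-coordinates in these blocks. Then

$$\big|\,\|Z(I)\|-\sigma_{r\ell}\big|\le mr\|X_0\|.\tag{17}$$

Potter's bounds for slowly varying functions give $\sigma_{r\ell}\le C(r/N)^{1/4}\sigma_n$ and $\sigma_n\ge n^{2/5}$. Since $N\le n^{1/3}$, it follows that $\|Z(I)\|\le C(r/N)^{1/4}\sigma_n$.

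By Cauchy–Schwarz under the product law, $\chi_\ell(r,N)$ bounds the correlation between functions of two subintervals of $(0,N]$ separated by a gap of length $r$. Split $(N/2,N]$ into the intervals $(N/2+\lfloor r/2\rfloor,\,N/2+r]$ for $r=1,2,4,\dots,N/2$. We obtain

$$\big|E\,Z(0,N/2]\,Z(N/2,N]\big|\le C\epsilon_p\sigma_n^2.$$

Together with (17), this gives $|\sigma_n^2-2\sigma_{n/2}^2|\le C(\epsilon_p+n^{-1/15})\sigma_n^2$. Equivalently,

$$\left|\frac{h(2^{p-1})}{h(2^p)}-1\right|\le C(\epsilon_p+2^{-p/15}).$$

The right side is summable, so $h(2^p)$ converges to a limit in $(0,\infty)$. By the uniform convergence theorem for slowly varying functions, $h(n)$ has the same limit. ∎

## 6. The threshold for $g$-measures

In this section $P^x$ denotes the law of $(X_1,X_2,\dots)$ generated by $g$ from the past $x$. Constants may depend on $g$.

Relative entropy is at most the $\chi^2$ divergence, and $g$ is bounded below. So, if $x$ and $y$ agree in their last $s$ symbols, the chain rule gives

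$$\mathrm{KL}\big(P^x|_{(0,n]}\,\big\|\,P^y|_{(0,n]}\big)\le C\sum_{k=s}^{s+n-1}v_k^2.\tag{18}$$

If $\sum v_k^2<\infty$, the Bretagnolle–Huber inequality $d_{TV}^2\le1-e^{-\mathrm{KL}}$ therefore gives

$$\gamma:=\sup_{x,y}d_{TV}(P^x,P^y)<1.\tag{19}$$

### Proof of Theorem 4(a)

In sums below, $s$ ranges over powers of two. Since $v_n$ is nonincreasing, the hypothesis is equivalent to $\sum_s\sqrt s\,v_s<\infty$. It implies $\sum v_k^2<\infty$, so (19) holds.

Let $\tau_P(Z)$ be the least $\tau\ge 0$ such that $E_Pe^{u(Z-E_PZ)}\le e^{u^2\tau^2/2}$ for all real $u$. We use three standard facts:

- (i) $\tau_P$ is a seminorm, and $\tau_P(Z)\le\|Z\|_\infty$;
- (ii) $\tau_P(Z)^2\le\tau_P(E[Z\mid\mathcal F])^2+\operatorname{ess\,sup}\tau_{P(\cdot\mid\mathcal F)}(Z)^2$;
- (iii) $|E_{P'}Z-E_PZ|\le\tau_P(Z)\sqrt{2\,\mathrm{KL}(P'\|P)}$.

Let $\Lambda_n\in[1,\sqrt n]$ be the least number at least one such that $\tau_{P^x}(f)\le\Lambda_n\|\delta f\|$ for all pasts $x$ and all functions $f$ of $n$ symbols.

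Fix such an $f$ with $\|\delta f\|=1$. Put $c_i=\delta_if$, with $c_i=0$ for $i>n$. For $t\ge0$, let $\beta_t$ be the supremum of $E^xh-E^yh$ over all pasts $x,y$ and all functions $h$ of the first $(n-t)_+$ symbols with $\delta_ih\le c_{t+i}$. In particular $\beta_t=0$ for $t\ge n$.

For such an $h$, put $h_k=E^y[h\mid X_1,\dots,X_k]$. For a word $z$ of length $k$ we have $h_k(z)=E^{yz}h(z,\cdot)$. This yields

$$|h_k(z)-E^yh(z,\cdot)|\le\beta_{t+k},\qquad \operatorname{osc}h_k\le\sum_{i=1}^kc_{t+i}+\beta_{t+k}.\tag{20}$$

The function $z\mapsto E^yh(z,\cdot)$ has $i$-th oscillation at most $c_{t+i}$.

For a power of two $s_0$, telescoping gives

$$E^xh-E^yh=(E^x-E^y)h_{s_0}+\sum_{s_0\le s<n}E^x[h_{2s}-h_s].$$

Given the first $s$ symbols $z$, the conditional $P^x$-mean of $h_{2s}-h_s$ is $(E^{xz}-E^{yz})h_{2s}(z,\cdot)$. Bound this using (iii), (18), (20) and (i). Bound the first term using (19) and (20). The result is

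$$\beta_t\le\gamma\Big(\sum_{i=1}^{s_0}c_{t+i}+\beta_{t+s_0}\Big)+C_0\sum_{s_0\le s<n}\sqrt s\,v_s\Big(\Lambda_n\|c_{(t+s,t+2s]}\|+\beta_{t+2s}\Big).$$

Choose $s_0$ with $C_0\sum_{s\ge s_0}\sqrt s\,v_s\le(1-\gamma)/2$. Take $\ell^2$ norms in $t\ge0$, and move the terms containing $\beta$ to the left. We get

$$\|\beta\|\le C\Big(1+\Lambda_n\sum_{s<n}s\,v_s\Big).$$

Hence, for $n\ge6$, some $t\in[n/3,2n/3]$ satisfies $\beta_t\le\xi_n\Lambda_n$, where

$$\xi_n=Cn^{-1/2}\Big(1+\sum_{s<n}s\,v_s\Big).$$

Condition on the first $t$ symbols, and put $\Lambda'=\Lambda_{\lfloor2n/3\rfloor}$. By (ii), (i), and (20) applied to $f$,

$$\tau_{P^x}(f)^2\le\big(\Lambda'\|c_{(0,t]}\|+\beta_t\big)^2+\Lambda'^2\|c_{(t,n]}\|^2\le(\Lambda'+\beta_t)^2.$$

Therefore $(1-\xi_n)\Lambda_n\le\Lambda_{\lfloor2n/3\rfloor}$. Along any orbit of $n\mapsto\lfloor2n/3\rfloor$, the sum of $\xi_n$ over the terms $n\ge n_0$ is at most

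$$Cn_0^{-1/2}+C\sum_s\sqrt s\,v_s\min\big(1,\sqrt{s/n_0}\big).$$

This is less than $\frac12$ for large $n_0$. It follows that $\sup_n\Lambda_n<\infty$.

Finally, under the $g$-measure, the law of the future given the past $x$ is $P^x$. By (iii) and (18), the function $x\mapsto E^xf$ oscillates by at most $C\|\delta f\|$. Facts (i) and (ii) now give (GCB). ∎

### Proof of Theorem 4(b)

*The kernel.* We may assume $w_n\to0$; otherwise replace $w_n$ by $(\inf_kw_k)/\sqrt n$. For $j\ge0$, put $a_j=w_{2^{j+1}}-w_{2^{j+2}}$. Cauchy condensation and Tonelli's theorem give $\sum_j2^{j/2}a_j=\infty$. Define

$$b_j=\min(1,2^{j/2}a_j),\qquad\eta_j=\frac{b_j}{8(1+b_0+\dots+b_j)},\qquad\lambda_j=2^{-j/2}\eta_j.$$

The Abel–Dini theorem gives $\sum\eta_j=\infty$ and $\sum\eta_j^2<\infty$. Also $\lambda_j\le a_j$ and $\sum\lambda_j<\frac12$. With $\operatorname{sgn}0=0$, set

$$Z_j(x)=\sum_{2^j\le k<2^{j+1}}x_{-k},\qquad g(\pm1\mid x)=\frac12\Big(1\pm\sum_j\lambda_j\operatorname{sgn}Z_j(x)\Big).$$

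For $2^j\le n<2^{j+1}$ we have $v_n\le\sum_{i\ge j}\lambda_i\le w_{2^{j+1}}\le w_n$. Moreover, by Young's inequality,

$$\sum_{n\ge1}v_n^2\le\sum_j\Big(\sum_{i\ge j}2^{(j-i)/2}\eta_i\Big)^2<\infty.$$

*Uniqueness and mixing.* Let $d(n)$ be the largest total variation distance between the laws of $(X_i)_{i>n}$ under two pasts. Couple the first $k$ symbols maximally. Then (18), (19) and Pinsker's inequality give

$$d(k+n)\le\gamma\,d(n)+C\Big(\sum_{i\ge k}v_i^2\Big)^{1/2}.$$

Letting $n\to\infty$ and then $k\to\infty$ shows that $d(n)\to0$. So the $g$-measure $\mu$ is unique and $\phi$-mixing, and it is the limit of the shifts of any $P^x$. By uniqueness, it is invariant under a global change of sign.

*Positive correlations.* The function $g(+1\mid x)$ is increasing in $x$. Under $P^x$, the symbols can therefore be realized as increasing functions of independent uniform variables. By Harris's inequality and passage to the limit, increasing local functions are nonnegatively correlated under $\mu$.

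*Anticoncentration.* The chain can also be generated as follows. At each step, with probability $\frac12$ output a fresh fair sign, and otherwise use the increasing kernel $2g-\frac12$. Given all the other randomness, $S_n$ is strictly increasing in each fair sign used up to time $n$. Its level sets are thus antichains. The number of such signs is binomial with parameters $n$ and $\frac12$, so Sperner's theorem gives $\sup_kP^x(S_n=k)\le C/\sqrt n$. Consequently $E_\mu|Z_j|\ge c\,2^{j/2}$ for some $c>0$.

*Conclusion.* The last two paragraphs give

$$\sum_{2^j\le k<2^{j+1}}E_\mu[X_0X_{-k}]=\sum_i\lambda_iE_\mu[Z_j\operatorname{sgn}Z_i]\ge\lambda_jE_\mu|Z_j|\ge c\,\eta_j.$$

The covariances are nonnegative and their sum diverges. Hence $\operatorname{Var}(S_n)/n\to\infty$, whereas (GCB) would imply $\operatorname{Var}(S_n)=O(n)$. ∎
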